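\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\sD}{\mathsf D}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{The exact size of Stein's square function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the order of magnitude of the $L^p(\R^n)$ norm of Stein's square function for all $n\ge2$ and $p\ge2$. The estimate is two-sided, it is uniform near the critical exponent, and it holds for every smooth closed hypersurface of positive curvature. We also find the exact factor that replaces $R^\e$ in the single-scale estimate.
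\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $\rho$ be a positive smooth function on $\R^n\setminus\{0\}$, homogeneous of degree one. We assume that $\Sigma=\{\rho=1\}$ has nonvanishing Gaussian curvature. The classical case is $\rho(\xi)=|\xi|$. The Bochner--Riesz means and Stein's square function of order $\la$ are
\[
T^\la_tf=\Big(1-\frac{\rho(D)^2}{t^2}\Big)_+^\la f,\qquad
G^\la f=\Big(\int_0^\infty|\partial_tT_t^\la f|^2\,t\,dt\Big)^{1/2}.
\]
Put $p_c=\frac{2n}{n-1}$ and $\la(p)=\max\{\frac12,\frac n2-\frac np\}$. We prove the following.

\begin{theorem}\label{main}
Fix $p_1<\infty$. For $2\le p\le p_1$ and $\la(p)<\la\le\la(p)+1$,
\begin{equation}\label{maineq}
\|G^\la\|_{L^p\to L^p}\sim\big(\la-\tfrac12\big)^{-\frac1p}\big(\la-\la(p)\big)^{\frac1p-\frac12},
\end{equation}
with constants that depend only on $\rho$ and $p_1$.
\end{theorem}

Thus $G^\la$ is bounded in the whole conjectured range, for every such $\Sigma$. For $p\le p_c$ its norm is comparable to its $L^2$ norm. For fixed $p>p_c$ the rate of growth is different, and \eqref{maineq} also describes the transition between the two regimes.

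The operator goes back to Stein \cite{St}. Boundedness for $\la>\la(p)$ was proved by Carbery \cite{C} in the plane, and by Christ \cite{Ch} and Seeger \cite{Se1} for $p\ge\frac{2(n+1)}{n-1}$. The range was widened in \cite{LRS,L,GJW}. Gan, Oh and Wu \cite{GOW} reached $p>p_n$, where $p_n$ is the restriction exponent of Hickman and Zahl. In October 2026, OpenAI \cite{OAI} released a proof of the local smoothing conjecture in all dimensions; see \cite{Te,W} for accounts of it. For $\rho=|\xi|$ this yields boundedness for all $p\ge2$ and $\la>\la(p)$, and a single-scale estimate at $p_c$ with the loss $(\log R)^{2/p_c}$. That argument rests on an exact identity for the round cone, and it does not give the size of the norm. For $p>\frac{2(n+1)}{n-1}$, the exponent $\frac1p-\frac12$ in \eqref{maineq} matches the $L^{p,2}\to L^p$ endpoint estimate of Lee and Seeger \cite{LS}.

Theorem \ref{general} below gives the exact single-scale norm for all $p\ge2$. At $p_c$ it is $(\log R)^{1/p_c}$. We do not treat $p<2$, Lorentz endpoints, or surfaces whose curvature vanishes.

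\subsection{Applications}

The first application is a multiplier theorem of the type in \cite{CGT}, with an explicit constant.

\begin{corollary}\label{cor1}
Let $0\not\equiv\varphi\in C_c^\infty(0,\infty)$. For $p,\la$ as in Theorem \ref{main}, the $L^p$ norm of $m(\rho(D))$ is at most a constant times $\sup_{t>0}\|\varphi\,m(t\,\cdot)\|_{H^\la(\R)}$ times the right side of \eqref{maineq}.
\end{corollary}

The second is a by-product of the proof. Define a measure $d\omega$ on $\Sigma$ by $d\xi=\tau^{n-1}d\tau\,d\omega$, where $\xi=\tau\omega$, and let $Eg(x)=\int_\Sigma e^{ix\cdot\omega}g(\omega)\,d\omega$.

\begin{corollary}\label{cor2}
For $p_c<p\le p_1$ we have $\|E\|_{L^{p_c}(\Sigma)\to L^p(\R^n)}\sim(p-p_c)^{-1/p}$.
\end{corollary}

\subsection{A sketch of the main ideas}

By duality we must estimate $\int|e^{-itP(D)}f|^2w\,dx$, where $P=\rho^2/2$ and $w\in L^n$. We triple the variables and solve a quaternionic Monge--Amp\`ere equation with right side $w^n$. The solution $U\le0$ is subharmonic along the maps $z\mapsto x+z\otimes v$, $z\in\R^3$, and its Laplacian dominates $w$. An inequality of B\l ocki \cite{B} bounds $U$ in $L^n$ with one logarithm. A Gaussian quantization of $U$ along the flow is almost subharmonic in $z$. Green's formula in $\R^3$ then gives a weighted estimate whose time weight is $1/|t|$, which is exactly the weight in $G^{1/2}$.

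The quaternionic Monge--Amp\`ere equation and the positivity of a Gaussian current are ideas of \cite{OAI}; our Lemma \ref{quad} is a Schr\"odinger version of that positivity. In \cite{OAI} the equation is solved on each time fiber and its energy is tracked. We solve it once and use the solution as a multiplier, much as Serre \cite{Ser} uses the real equation. We use no result of \cite{OAI}. Our only nonclassical input is Alesker's theory \cite{A1,A2}.

Three more points are needed to avoid every loss. First, when $P$ is not quadratic, the errors are bounded by the same positive quantity at larger scales, and so can be absorbed. This is an additive form of the iteration in \cite{PS}. Second, one solution $U$ serves all lower frequencies at once. Third, for $p>p_c$ we treat the $M$ largest values separately and pay only a power of $\log M$, wherever they lie. This refines the $\e$-removal arguments of \cite{Tao,HNS}.

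\medskip
\noindent{\bf Organization of the paper.} Section 2 states the single-scale theorem and the main estimate. Section 3 deduces the upper bounds from that estimate. Sections 4 and 5 prove the weighted inequality. Section 6 treats sparse sets, and Section 7 proves the main estimate. Appendix A contains a Gaussian computation, and Appendix B the lower bounds.

\medskip
\noindent{\bf Notation.}

\noindent$\bullet$ Implicit constants may depend on $\rho$, $p_1$ and fixed cutoffs, but not on $p$, $\la$, $R$. An error is \emph{negligible} if it is $O(R^{-N})$ times the size of the data for every $N$.

\noindent$\bullet$ $\jb x=(1+|x|^2)^{1/2}$ and $\phi_\ell(x)=\ell^{-n}\jb{x/\ell}^{-100n}$. If $u$ has spectrum in $B(0,C/\ell)$, then $\sup_{B(x,C\ell)}|u|^2\lesssim|u|^2*\phi_\ell(x)$. We call this \emph{local constancy}.

\medskip
\noindent{\bf Some numbers.}

\noindent$\bullet$ $q=p_c/2=n'$, $r=(p/2)'$ and $\al=\frac n{p_c}-\frac np$. Thus $1+2\al=n/r$. For $p\ge p_c$ we have $\la(p)=\frac12+\al$ and $r\le n$.

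\noindent$\bullet$ $J=\log_2R$, $J_\al=\min\{J,1/\al\}$ and $c_0=10^{-4}n^{-2}$.

\section{General statement}

Let $\chi\not\equiv0$ be a smooth function of $\rho$ supported in $\{\frac14\le\rho\le1\}$, and let $0\not\equiv\eta\in C_c^\infty(\R)$. The single-scale square function is
\[
\Sq_Rf=\Big(R\int_\R\big|\eta\big(R(\rho(D)-t)\big)\chi(D)f\big|^2dt\Big)^{1/2}.
\]
It is the continuous version of the square function in \cite[Section 2]{GOW}, where the bound $C_\e R^{\al+\e}$ is proved for $p>p_n$.

\begin{theorem}\label{general}
For $R\ge2$,
\[
\|\Sq_R\|_{L^p\to L^p}\sim
\begin{cases}
(\log R)^{(n-1)(\frac12-\frac1p)},&2\le p\le p_c,\\
R^\al\min\{\log R,1/\al\}^{1/p},&p_c\le p\le p_1.
\end{cases}
\]
\end{theorem}

The function $\rho^2/2$ is uniformly convex. Taking a regularized maximum with a small multiple of $\jb\xi^2$, we get a smooth function $P$ on $\R^n$ that equals $\rho^2/2$ for $\rho\ge\frac18$. Write $V=\nabla P$ and $H=\nabla^2P$. Then $H\sim I$, and all derivatives of $H$ are bounded. Both upper bounds come from the next estimate.

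\begin{proposition}\label{block}
Let $p_c\le p\le p_1$ and let $R$ be large. Given functions $f_k$, put $F=(\sum|f_k|^2)^{1/2}$, $u_k(\cdot,t)=e^{-itP(2^kD)}\chi(2^kD)f_k$ and
\[
\mu=\sum_{0\le k\le c_0J}\int_{R^{1-c_0}\le|t|\le R}|u_k(\cdot,t)|^2\frac{dt}{|t|^{1+2\al}}.
\]
\begin{enumerate}
\item[(a)] We have $\|\mu\|_{p/2}\lesssim J^{1/r}J_\al^{2/p}\|F\|_p^2$.
\item[(b)] If only $k=0$ and $R/2\le|t|\le R$ are kept in $\mu$, then $\|\mu\|_{p/2}\lesssim J_\al^{2/p}\|F\|_p^2$.
\end{enumerate}
\end{proposition}

\section{Reductions}

In this section we assume Proposition \ref{block}. We may take $\widehat f\in C_c^\infty(\R^n\setminus\{0\})$.

\subsection{Passing to an evolution}

We argue as in \cite{KS}. Let $\nu_x$ be the push-forward of $e^{ix\cdot\xi}\widehat f(\xi)\,d\xi$ under $\log\rho$. The Mellin transform of $2\la\tau^2(1-\tau^2)_+^{\la-1}$ is $\la B(1+i\gamma/2,\la)$, whose modulus is $\sim\jb\gamma^{-\la}$. Plancherel's theorem gives
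\begin{equation}\label{mellin}
G^\la f(x)\sim\|\nu_x\|_{H^{-\la}(\R)}.
\end{equation}
Choose $\chi$ with $\sum_k\chi(2^{-k}\xi)=1$. Squared Sobolev norms are additive, up to constants, over smooth partitions of unity at unit scale. They are also invariant under diffeomorphisms of compact intervals. Hence
\begin{equation}\label{evol}
|G^\la f|^2\sim\sum_{k\in\mathbb Z}\int\big|e^{-itP(2^{-k}D)}\chi(2^{-k}D)f\big|^2\jb t^{-2\la}dt,
\end{equation}
and here $P$ may be replaced by $\rho$. The duality of $H^\la$ and $H^{-\la}$ shows that
\[
\sum_k|\chi(2^{-k}D)m(\rho(D))f|^2\lesssim\sup_t\|\varphi\,m(t\,\cdot)\|_{H^\la}^2\,|G^\la f|^2 .
\]
So Corollary \ref{cor1} follows from Theorem \ref{main} and Littlewood--Paley theory.

Similarly, for every integer $N$,
\begin{equation}\label{sqevol}
|\Sq_Rf|^2=\int|e^{it\rho(D)}\chi(D)f|^2|\widehat\eta(\tfrac tR)|^2\frac{dt}{2\pi R}
\lesssim_N\int|e^{-itP(D)}\chi(D)f|^2\jb{\tfrac tR}^{-2N}\frac{dt}R.
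\end{equation}
Here we used the invariance of the norms $\sum_{l\le N}R^{-l}\|h^{(l)}\|_2$ under diffeomorphisms. Decompose $t$ dyadically and apply Proposition \ref{block}(b). This gives the upper bound in Theorem \ref{general} for $p\ge p_c$. Interpolation with $p=2$ gives the rest.

\subsection{Summing over frequencies}

The next step is in the spirit of \cite{Se2}.

\begin{lemma}\label{sumfreq}
Let $p_c\le p\le p_1$, let $R$ be large, and put
\[
\mu_k=\int_{R^{1-c_0}\le|t|\le R}|e^{-itP(2^{-k}D)}\chi(2^{-k}D)f|^2|t|^{-1-2\al}dt .
\]
Then $\|\sum_{k\in\mathbb Z}\mu_k\|_{p/2}\lesssim J^{1/r}J_\al^{2/p}\|f\|_p^2$.
\end{lemma}

\begin{proof}
Let $f_k=\tilde\chi(2^{-k}D)f$, where $\tilde\chi$ is an annular cutoff with $\tilde\chi\chi=\chi$. Group the $k$ into blocks of $\lfloor c_0J\rfloor$ consecutive integers. By the triangle inequality we may keep only every $C$-th block, so that frequencies in different blocks differ by a factor at least $R^2$. Enumerate these blocks increasingly by $i$.

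Let $\ell_i$ be the least $2^{-k}$ in block $i$, and let $\mathbb E_i$ denote averaging over dyadic cubes of side $\ell_i$. On each such cube, let $X_i$ be the supremum of $\sum\mu_k$ over the block. Put $F_i^2=\sum|f_k|^2$, again over the block. Local constancy and Proposition \ref{block}(a) give
\[
\|X_i\|_{p/2}\lesssim J^{1/r}J_\al^{2/p}\|F_i\|_p^2 .
\]
The kernels of block $i$ decay rapidly beyond distance $\ell_{i-1}$. So the unitarity of the evolution gives $\mathbb E_{i-1}X_i\lesssim J_\al\,F_i^2*\phi_{\ell_{i-1}}$.

Let $a=p/2$, $S=\sum X_i$ and $S_i=\sum_{i'\le i}X_{i'}$. Then $S^a\lesssim\sum X_i^a+\sum X_iS_{i-1}^{a-1}$. Integrating and using H\"older's inequality, we obtain
\[
\|S\|_a\lesssim\Big(\sum\|X_i\|_a^a\Big)^{1/a}+\Big\|\sum\mathbb E_{i-1}X_i\Big\|_a .
\]
We have $\sum\|F_i\|_p^p\le\|\sum F_i^2\|_a^a\lesssim\|f\|_p^p$. By duality and the maximal theorem, $\|\sum F_i^2*\phi_{\ell_{i-1}}\|_a\lesssim\|f\|_p^2$. Since $J_\al\le J^{1/r}J_\al^{2/p}$, the lemma follows.
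\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
Let $p\ge p_c$ and write $\la=\frac12+\al+\e$. Bounded times in \eqref{evol} contribute $O(\|f\|_p^2)$ in $L^{p/2}$, by Littlewood--Paley theory. Cover the other times by the ranges in Lemma \ref{sumfreq}, with $J$ running through a geometric progression. Since $1/r\ge1/n$,
\[
\|G^\la\|_{L^p\to L^p}^2\lesssim1+\sum_J2^{-\e J}J^{1/r}J_\al^{2/p}\lesssim\e^{-1/r}(\al+\e)^{-2/p}.
\]
This is the claim. For $2\le p\le p_c$, interpolate between $p_c$ and $p=2$, where the norm is $\sim(\la-\frac12)^{-1/2}$ by \eqref{mellin}.
\end{proof}

\section{Plurisubharmonic weights}

Let $e_0=1,e_1,e_2,e_3$ be the basis of the quaternions $\mathbb H$. Write points of $\mathbb H^n$ as $Y=\sum_aY^ae_a$ with $Y^a\in\R^n$. The quaternionic Hessian of a real function $u$ is
\[
(\cH u)_{jk}=\sum_{a,b}e_a\bar e_b\,\frac{\partial^2u}{\partial Y_j^a\partial Y_k^b}.
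\]
It is Hermitian with trace $\Delta u$. We call $u$ \emph{plurisubharmonic} (psh) if $\cH u\ge0$. For convex $g$ we have $\cH g(u_1,\dots,u_m)\ge\sum\partial_ig\,\cH u_i$. We use two results of Alesker.

\begin{enumerate}
\item[(A1)] \cite{A1} The Moore determinant of a Hermitian matrix is the product of its eigenvalues. Its polarization is nonnegative on nonnegative matrices. Write $\sD(u_1,\dots,u_n)$ for its value on the Hessians of smooth functions. If $u_0$ or $u_1$ has compact support, then
\[
\int u_0\,\sD(u_1,u_2,\dots,u_n)=\int u_1\,\sD(u_0,u_2,\dots,u_n).
\]
\item[(A2)] \cite{A2} Let $h>0$ be smooth on a closed ball of $\mathbb H^n$. Then $\det\cH u=h$ has a psh solution that is smooth on the closed ball and zero on its boundary.
\end{enumerate}

Let $\Y=\{Y^0=0\}=(\R^n)^3$. Functions on $\Y$ are viewed as independent of $Y^0$. By cutting off $Y^0$ at a large scale, one sees that (A1) also holds on $\Y$. We identify $x\in\R^n$ with $(x,0,0)\in\Y$. For $z\in\R^3$ and $v\in\R^n$, put $z\otimes v=(z_1v,z_2v,z_3v)$ and
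\[
\Delta_vU=\sum v_jv_k(\cH U)_{jk}=\Delta_zU(\,\cdot+z\otimes v)\big|_{z=0}.
\]

Let $\cU$ be the class of psh functions $U\le0$ on $\Y$ that have bounded derivatives of all orders and tend to $0$ at infinity. Let $\kappa=c\jb Y^{-10n}$ have integral one. Put $\kappa_\si=\si^{-3n/2}\kappa(\cdot/\sqrt\si)$ and $U_\si=U*\kappa_\si$. Then $U_\si\in\cU$. By subharmonicity, $|U_\si|$ decreases in $\si$ and is at most $|U|$. For any $h\ge0$,
\begin{equation}\label{temp}
|\partial^\beta(h*\kappa_\si)(Y)|\lesssim_\beta\si^{-|\beta|/2}\big\langle(Y-Y')/\sqrt\si\big\rangle^{10n}\,h*\kappa_\si(Y').
\end{equation}

\begin{lemma}\label{pot}
For every $0\le w\in C_c^\infty(\R^n)$ there is $U\in\cU$ with the following properties.
\begin{enumerate}
\item[(a)] $\si\Delta U_\si\gtrsim w*\phi_{\sqrt\si}$ on $\R^n$, for every $\si\ge1$.
\item[(b)] $\|U_1\|_{L^n(Q)}\lesssim\log R\,\|w\|_n$ for every cube $Q\subset\R^n$ of side $R\ge2$. If $w$ is supported in a cube of side $R$ at distance at least $10nR$ from $Q$, then $\log R$ can be replaced by $(\log R)^{1/q}$.
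\end{enumerate}
\end{lemma}

\begin{proof}
Let $h=w(Y^1)^n\varphi(Y^2,Y^3)$, where $\varphi\ge0$ is a bump with $\varphi\ge1$ on the unit ball. By (A2), solve $\det\cH u=h+\Lambda^{-3n-1}$ in the ball of radius $\Lambda$ in $\mathbb H^n$. Then $u\le0$, and $\Delta u\ge nh^{1/n}$ by the arithmetic-geometric mean inequality.

\emph{Step 1: B\l ocki's argument.} Let $g_0$ be smooth and nonincreasing, with $0\le g_0\le1$ and $g_0=0$ near $0$. Put $g_k(t)=\int_t^0g_{k-1}$. For $k\ge1$ the function $g_k$ is convex, so $\cH g_k(u)\ge-g_{k-1}(u)\cH u$. If $\Phi\le0$ and the omitted entries are psh, then (A1) gives
\[
\int g_k(u)\,\sD(\Phi,\dots)=\int\Phi\,\sD(g_k(u),\dots)\le\int|\Phi|\,g_{k-1}(u)\,\sD(u,\dots).
\]
Iterate and let $g_0\uparrow1$ on $(-\infty,0)$. For bounded smooth psh $\Phi_j\le0$ we obtain
\begin{equation}\label{blocki}
\int|u|^n\,\sD(\Phi_1,\dots,\Phi_n)\le n!\prod_{j<n}\|\Phi_j\|_\infty\int|\Phi_n|\det\cH u .
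\end{equation}

For an interval $I$ with $|I|\ge1$, let $\theta_I\ge0$ be a smooth product cutoff on $\R^3$. We take it equal to $1$ on $I\times[-1,1]^2$ and supported in the unit neighborhood of this set. Let $N_I=-\theta_I*(4\pi|\cdot|)^{-1}$. Then $\Delta N_I=\theta_I$ and $|N_I|\lesssim\log(2+|I|)$. Also $|N_I|\lesssim|I|/d$ at distance $d$ from $I\times\{0\}$.

Take $\Phi_j=N_{I_j}(Y_j-y_j)$, where $y\in\Y$ and $Y_j=(Y_j^1,Y_j^2,Y_j^3)$. The Hessian of $\Phi_j$ has a single nonzero entry, so $n!\,\sD(\Phi_1,\dots,\Phi_n)=\prod\theta_{I_j}(Y_j-y_j)$.

\emph{Step 2: proof of} (b). Average $u$ in $Y^0$ against a smooth probability density adapted to $\{|Y^0|\le\Lambda/2\}$. By \eqref{blocki} and Jensen's inequality, these averages are bounded in $L^n_{loc}(\Y)$ as $\Lambda\to\infty$. Let $U^0\le0$ be a weak limit. Derivatives in $Y^0$ fall on the density and vanish in the limit. So $\cH U^0\ge0$ and $\Delta U^0\ge nh^{1/n}$ as distributions, and
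\begin{equation}\label{boxes}
\int_{y+(\prod I_j)\times[-1,1]^{2n}}|U^0|^n\lesssim\prod_{j<n}\log(2+|I_j|)\cdot\sup_{\operatorname{supp}h}|\Phi_n|\cdot\|w\|_n^n .
\end{equation}
Any index can play the role of $n$ here. Let $U$ be a mollification of $U^0$ at scale $\frac1{10}$. With unit intervals, \eqref{boxes} shows that $U\in\cU$.

With $|I_j|\sim R$, integrating \eqref{boxes} against $\kappa(y)$ by Minkowski's inequality gives the first claim in (b). In the separated case, take as the last index a coordinate in which the two cubes are far apart. Then $|\Phi_n|\lesssim1$ on $\operatorname{supp}h$ when $|y|\le R$. The other $y$ have $\kappa$-mass $O(1/R)$. This proves (b).

\emph{Step 3: proof of} (a). We claim the Lelong-type inequality
\begin{equation}\label{lelong}
\int_{\Omega_\ell}\Delta U\lesssim\ell^{2-2n}\int_{|Y|\le20n\ell}\Delta U,\qquad\Omega_\ell=[-\ell,\ell]^n\times[-1,1]^{2n},\quad\ell\ge1 .
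\end{equation}
The left side dominates $\int_{|x|\le\ell/2}w$, and the right side is $\lesssim\ell^{n+2}\Delta U_{\ell^2}(0)$. So (a) follows from \eqref{lelong}, its translates and \eqref{temp}.

Let $N=N_{[-2\ell,2\ell]}$, and let $d$ be one plus the distance to the segment $[-2\ell,2\ell]\times\{0\}$. Then $|\nabla^lN|\lesssim d^{-l}$ for $l=1,2$. For a large constant $K$ we also have $e^{KN}\lesssim\min\{1,d/\ell\}^2$. Hence $|\nabla^le^{KN}|\lesssim\ell^{-l}$ for $l\le2$.

Put $\Phi_0=\log\sum_je^{KN(Y_j)}$, which is psh. On $\Omega_\ell$ the numbers $N(Y_j)$ differ by $O(1)$, so $\cH\Phi_0\gtrsim I$ there. Where $|Y|\ge10n\ell$, some $N(Y_j)$ is $O(1)$, so $|\nabla^l\Phi_0|\lesssim\ell^{-l}$ for $l\le2$.

Let $\zeta$ be a cutoff at scale $\ell$, equal to $1$ for $|Y|\le10n\ell$ and supported in $|Y|<20n\ell$. Let $\Phi_*=C|Y|^2/\ell^2$. For large $C$, the function $\Phi=\zeta\Phi_0+\Phi_*$ is psh. By (A1), $\sD(U,\Phi,\dots,\Phi)$ and $\sD(U,\Phi_*,\dots,\Phi_*)$ have the same integral over $|Y|\le20n\ell$. The first is nonnegative, and is $\gtrsim\Delta U$ on $\Omega_\ell$. The second is $\sim\ell^{2-2n}\Delta U$. This proves \eqref{lelong}.
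\end{proof}

\section{The weighted estimate}

\subsection{Symbols}

We use the Weyl quantization $\Op$; see \cite[Chapter 4]{Z}. A weight $m>0$ on $\R^{2n}$ is \emph{tempered} if $m(X)\lesssim\jb{X-X'}^Cm(X')$. We write $a\in S(m)$ if all derivatives of $a$ are $O(m)$. Put
\[
\cQ_\si(m,\psi)=(2\pi)^{-n}\iint m(x,\xi)|\langle\psi,g^\si_{x,\xi}\rangle|^2dx\,d\xi,\quad
g^\si_{x,\xi}(y)=(\pi\si)^{-\frac n4}e^{iy\cdot\xi-\frac{|y-x|^2}{2\si}}.
\]
The form $\cQ_1(m,\cdot)$ has a Weyl symbol $\tilde m\in S(m)$, namely a Gaussian average of $m$. For $a\in S(m)$ we have $|\langle\Op(a)g^1_X,g^1_{X'}\rangle|\lesssim_Nm(X)\jb{X-X'}^{-N}$. Schur's test then gives
\begin{equation}\label{schur}
|\langle\Op(a)\psi,\psi\rangle|\lesssim\cQ_1(m,\psi).
\end{equation}
The same statements hold \emph{at scale $\si$}, that is, in the variables $(x/\sqrt\si,\sqrt\si\xi)$. In particular, $\cQ_\si(m,\psi)\sim\cQ_{\si'}(m,\psi)$ if $\si\sim\si'$ and $m$ is tempered at that scale.

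Call a multiplier $k(\xi,\zeta)$ \emph{tame} if each of its derivatives is bounded by a power of $\jb\zeta$. Suppose all derivatives of a function $h$ are dominated by a tempered weight. Then the same is true of $k(\xi,D)h$ and its $\xi$-derivatives. Indeed, $k\jb\zeta^{-2N}$ has a kernel with any prescribed polynomial decay when $N$ is large.

We will use the following \emph{freezing principle}. Let $a\in S(m)$ be real and let $\Lambda\ge1$. Suppose that for each cube $\Theta$ of side $\Lambda$ there is a symbol $a_\Theta$ with $\Op(a_\Theta)\ge0$, such that all derivatives of $a-a_\Theta$ are $O(m/\Lambda)$ for $\xi\in\Theta$. Then
\begin{equation}\label{freeze}
\langle\Op(a)\psi,\psi\rangle\ge-C\Lambda^{-1}\cQ_1(m,\psi).
\end{equation}
To see this, take a partition $\sum\chi_\Theta^2=1$ adapted to boundedly overlapping cubes, and write $\chi_\Theta^\pm=\chi_\Theta(\xi\pm D_x/2)$. The operator $\Op(a)-\sum\chi_\Theta(D)\Op(a_\Theta)\chi_\Theta(D)$ has symbol
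\[
\tfrac12\sum(\chi_\Theta^+-\chi_\Theta^-)^2a+\sum\chi_\Theta^+\chi_\Theta^-(a-a_\Theta).
\]
The first multiplier is $\Lambda^{-2}$ times a tame one, and $\chi^+_\Theta\chi^-_\Theta$ vanishes unless $\xi\in\Theta$. So this symbol lies in $\Lambda^{-1}S(m)$, and \eqref{schur} applies.

\subsection{Quantizing a psh function}

In this subsection $P$ is any smooth phase with $H\sim I$. No bound on $V$ is assumed. Let $\zeta=(\zeta^1,\zeta^2,\zeta^3)$ be dual to $Y\in\Y$. Write $\zeta_j=(\zeta_j^1,\zeta_j^2,\zeta_j^3)\in\R^3$ and $\zeta_v=\sum v_j\zeta_j$. For $z=(t,z')\in\R\times\R^2$ with $s=|z'|$, put
\[
\bar V=\int_{-1/2}^{1/2}V(\xi+\theta\zeta^1)\,d\theta,\quad
\Psi=\sum H_{jk}(\xi)\,\zeta_j\cdot\zeta_k,\quad
K_z=e^{iz\cdot\zeta_{\bar V}-s\Psi/4}.
\]
For $U\in\cU$, let $B_z[U]$ be the operator with the real Weyl symbol $(K_z(\xi,D)U)(x)$. Since $\bar V\cdot\zeta^1=P(\xi+\zeta^1/2)-P(\xi-\zeta^1/2)$, we have
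\begin{equation}\label{conj}
B_{(t,z')}=e^{itP(D)}B_{(0,z')}e^{-itP(D)}.
\end{equation}
For $s>0$ let $A_z=\Delta_zB_z$. Its multiplier is $K_zb$, where, with $e=(0,z'/s)$,
\begin{equation}\label{bracket}
b=-|\zeta_{\b V}|^2-\tfrac i2(e\cdot\zeta_{\bar V})\Psi+\tfrac1{16}\Psi^2-\tfrac1{4s}\Psi ,\qquad \zeta_{\b V}:=\zeta_{\bar V}.
\end{equation}

\begin{lemma}\label{quad}
If $P$ is a quadratic polynomial and $z=(0,z')$ with $s=1$, then $A_z[U]\ge0$.
\end{lemma}

This is proved in Appendix A. For general phases we have the following substitute.

\begin{lemma}\label{garding}
Suppose the derivatives of $H$ are $O(\gamma)$, where $0<\gamma\le1$. Let $z=(0,z')$ with $0<s\le1$, and put $m=(\Delta_{V(\xi)}U_1+s^{-1}\Delta U_1)(x+z\otimes V(\xi))$.
\begin{enumerate}
\item[(i)] If $s=1$, then $\langle A_z[U]\psi,\psi\rangle\ge-C\gamma^{1/3}\cQ_1(m,\psi)$ and
\[
|\langle B_z[U]\psi,\psi\rangle|\lesssim\cQ_1\big(|U_1|(x+z\otimes V(\xi)),\psi\big).
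\]
\item[(ii)] There is $\delta_0>0$ such that $\langle A_z[U_1]\psi,\psi\rangle\gtrsim\cQ_1(m,\psi)$ whenever $s,\gamma\le\delta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The weight $m$ is tempered by \eqref{temp}, since $\Delta_vU\le2\Delta_{v'}U+2|v-v'|^2\Delta U$. We distinguish three types of multipliers.

Type 0 consists of the $\zeta_j\cdot\zeta_k$. Applied to $U$, these give real parts of entries of $\cH U$, up to sign, and so are bounded by $\Delta U$. Type 1 consists of $\zeta_V\cdot\zeta_j$ and the components of $\zeta_V\times\zeta_j$. These give the components of $\sum_lV_l(\cH U)_{lj}$, and so are bounded by $(\Delta_VU\,\Delta U)^{1/2}$. Type 2 is $-|\zeta_V|^2$, which gives $\Delta_VU$. Differentiating one of these multipliers in $\xi$ lowers its type or kills it.

The difference $\bar V-V$ is $\gamma$ times a tame multiplier, and
\[
\zeta_V(\zeta_j\cdot\zeta_k)=\zeta_j(\zeta_V\cdot\zeta_k)+\zeta_k\times(\zeta_V\times\zeta_j).
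\]
Therefore
\begin{equation}\label{types}
b=-|\zeta_V|^2-\Psi/(4s)+b',
\end{equation}
where $b'$ is a sum of multipliers of types 0 and 1 with tame coefficients. Moreover $K_z=e^{iz\cdot\zeta_V}k$, where $k-1$ is $s$ times a tame multiplier. The factor $e^{iz\cdot\zeta_V}$ moves the point $x$ to $x+z\otimes V$. Let $a$ denote the symbol of $A_z[U]$ in case (i), and of $A_z[U_1]$ in case (ii).

(i) Here $k$ is $e^{-c|\zeta|^2}$ times a tame multiplier, and $|\partial^\beta e^{c\Delta}h|\lesssim|h|*\kappa$. This gives $a\in S(m)$, and with \eqref{schur} it gives the bound for $B_z$.

Let $\Lambda=\gamma^{-1/3}$. Let $a_\Theta$ be the symbol obtained from the quadratic Taylor polynomial of $P$ at the center of $\Theta$. On $\Theta$, this replacement changes $V$ and $H$ by $O(\gamma\Lambda^2)=O(\Lambda^{-1})$, with all derivatives. So it changes $k$, and the coefficients in \eqref{types}, by $\Lambda^{-1}$ times multipliers of the same kinds. Now apply Lemma \ref{quad} and \eqref{freeze}.

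(ii) Types 0 and 1 contribute $O(\sqrt s\,m)$. Hence $a-m'\in\sqrt s\,S(m)$, where
\[
m'=\Big(\Delta_VU_1+\frac1{4s}\sum H_{jk}(\cH U_1)_{jk}\Big)(x+z\otimes V)\sim m .
\]
For the same reason, $\nabla_\xi m'$ and $\nabla_\xi m$ lie in $\sqrt{\delta_0}\,S(m)$, and then so does $\nabla_\xi\tilde m$. Fix $c>0$ with $m'\ge2c\tilde m$. Apply \eqref{freeze} to $a-2c\tilde m$ with $\Lambda=\delta_0^{-1/4}$. For $a_\Theta$ take the nonnegative function $(m'-2c\tilde m)(x,\xi_\Theta)$, where $\xi_\Theta$ is the center of $\Theta$. We get $\langle\Op(a)\psi,\psi\rangle\ge(2c-C\delta_0^{1/4})\cQ_1(m,\psi)$.
\end{proof}

\subsection{Green's formula}

We return to the phase $P$ of Section 2.

\begin{proposition}\label{green}
Let $U\in\cU$ and $L\ge1$, and let $z_0=(0,z_0')$ with $L\le|z_0|\le2L$. Let $\psi$ be a Schwartz function with spectrum in $\{\rho\le2\}$, and put $\psi_t=e^{-itP(D)}\psi$. Then
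\[
\iint|\psi_t(x)|^2\Delta U_1(x)\frac{dx\,dt}{L+|t|}\lesssim\cQ_L\big(|U_L|(x+z_0\otimes V(\xi)),\psi\big).
\]
\end{proposition}

\begin{proof}
Call the right side $\mathcal S$. Let $\si$ run over the powers of two with $\si\ge\si_0$, where $\si_0$ is a large constant. For $\epsilon>0$ let $G(z)=e^{-\epsilon|z-z_0|}/(4\pi|z-z_0|)$. Define
\begin{gather*}
I_\si(z)=\langle B_z[U_\si]\psi,\psi\rangle,\qquad
m^\si_z=(\Delta_VU_\si+s^{-1}\Delta U_\si)\big(x+(0,z')\otimes V\big),\\
X(\si)=\int_{s\le\delta_0\si}G(z)\,\cQ_\si(m_z^\si,\psi_t)\,dz .
\end{gather*}
Since $m^\si_z\lesssim_U\jb\xi^2+s^{-1}$, we have $\sup_\si X(\si)<\infty$.

The construction is covariant under the rescaling $Y\to\sqrt\si Y$, $z\to\si z$. This replaces $P$ by $\si P(\cdot/\sqrt\si)$, for which $\gamma=\si^{-1/2}$. So \eqref{conj} and Lemma \ref{garding}(ii) give
\[
\Delta I_\si(z)\gtrsim\cQ_\si(m^\si_z,\psi_t)\qquad(0<s\le\delta_0\si).
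\]
If $s>\delta_0\si$, choose a power of two $\si'>\si$ with $\delta_0\si'/2<s\le\delta_0\si'$. Then $\kappa_\si*\kappa_s\lesssim\kappa_{\si'}$. So Lemma \ref{garding}(i), rescaled by $s$, gives
\[
\Delta I_\si(z)\ge-C(\si')^{-1/6}\cQ_{\si'}(m_z^{\si'},\psi_t).
\]
Here $C$ depends on $\delta_0$ but not on $\si_0$.

The function $I_\si$ is bounded and locally Lipschitz, so $\Delta I_\si$ has no mass on the axis $s=0$. Since $(\epsilon^2-\Delta)G$ is the unit mass at $z_0$, we conclude that
\[
X(\si)\lesssim|I_\si(z_0)|+\epsilon^2\int G|I_\si|+\sum_{\si'>\si}(\si')^{-1/6}X(\si').
\]
By Lemma \ref{garding}(i) and the monotonicity of $|U_\si|$, we have $|I_\si(z_0)|\lesssim\mathcal S$. For $s\ge1$ we also have $|I_\si(z)|\lesssim\|U_s\|_\infty\|\psi\|_2^2$, and $\|U_s\|_\infty\to0$ as $s\to\infty$. So the middle term tends to zero with $\epsilon$, uniformly in $\si$. Take the supremum over $\si$ and fix $\si_0$ large enough to absorb the last term. We get $X(\si_0)\lesssim\mathcal S+o(1)$.

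Finally, let $s\le1$. By \eqref{temp}, $m_z^{\si_0}\gtrsim\jb\xi^{-C}\Delta U_1(x)$. Since $\psi_t$ has bounded spectrum, \eqref{schur} gives $\int|\psi_t|^2\Delta U_1\lesssim\cQ_{\si_0}(m_z^{\si_0},\psi_t)$. Keep only the part $s\le1$ of $X(\si_0)$, and let $\epsilon\to0$.
\end{proof}

Let $w,U$ be as in Lemma \ref{pot}. For $0<\tau\le1$ put $w^\tau=w(\cdot/\tau)$ and $U^\tau=U(\cdot/\tau)$. Lemma \ref{pot}(a) and monotonicity give
\begin{equation}\label{dilate}
\Delta(U^\tau)_1\gtrsim w^\tau*\phi_1,\qquad|(U^\tau)_L(x)|\le|U_1(x/\tau)|\quad(L\ge1).
\end{equation}

\begin{corollary}\label{weighted}
For every $k\ge0$,
\[
\iint|e^{-itP(2^kD)}\chi(2^kD)f|^2\,w\,\frac{dx\,dt}{\jb t}\lesssim\int|f|^2|U_1|\,dx .
\]
\end{corollary}

\begin{proof}
Rescale by $\tau=2^{-k}$ and apply Proposition \ref{green} to $U^\tau$ with $L=1$. On the left, use local constancy and \eqref{dilate}. On the right, use \eqref{temp}, \eqref{dilate} and the bound $|\langle\chi(D)f,g^1_{x,\xi}\rangle|^2\lesssim_N\jb\xi^{-N}|f|^2*\phi_1(x)$.
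\end{proof}

\section{The extension operator on sparse sets}

Partition $\Sigma$ into caps $\theta$ of diameter $\sim\delta$, by projecting radially the dyadic subcubes of the faces of $[-1,1]^n$. We consider families $g=(g_\iota)$ of functions on $\Sigma$, indexed by a measure space. Each index carries a dilation $\tau=\tau_\iota\in(0,1]$. Put $|g|^2=\int|g_\iota|^2d\iota$ and
\[
\cE_pg(x)=\Big(\int\tau^{2n/p}|Eg_\iota(\tau x)|^2d\iota\Big)^{1/2},\qquad
\|g\|_{[\delta]}^{p_c}=\sum_\theta|\theta|\Big(\frac1{|\theta|}\int_\theta|g|^2\Big)^{q}.
\]
The norm $\|g\|_{[\delta]}$ increases as $\delta$ decreases. It is $\gtrsim\|g\|_2$ and at most $\|g\|_{p_c}$.

\begin{lemma}\label{local}
If $L$ is large and all $\tau\ge1/L$, then on every ball $B_L$ of radius $L$,
\[
\|\cE_{p_c}g\|_{L^{p_c}(B_L)}\lesssim(\log L)^{1/p_c}\|g\|_{[L^{-1/2}]}.
\]
\end{lemma}

\begin{proof}
By modulation we may center the ball at $0$. Let $w$ be supported in it with $\|w\|_n=1$, and let $U$ be given by Lemma \ref{pot}. For a cap $\theta$ of size $L^{-1/2}$, put
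\[
\Gamma_\theta=\{y\in-\R_+V(\theta):L^3\le|y|\le L^4\},\qquad W_\theta=\inf_{y\in\Gamma_\theta}|y||U_1(y)|.
\]
Then $|\theta|W_\theta^n\log L\lesssim\int_{\Gamma_\theta}|U_1|^n$, so $\sum|\theta|W_\theta^n\lesssim(\log L)^{n-1}$. By duality and H\"older's inequality, it suffices to prove for a single function $g$ that
\begin{equation}\label{farfield}
\int|Eg|^2w^\tau\lesssim\tau\sum_\theta(1+W_\theta)\int_\theta|g|^2 .
\end{equation}

Let $m(x,\xi)$ be $L$ times the average of $|(U^\tau)_L|(x+z_0\otimes V(\xi))$ over the $z_0$ allowed in Proposition \ref{green}. This weight is tempered at scale $L$. The function $h(z)=|(U^\tau)_L|(x+z\otimes V(\xi))$ is nonnegative and superharmonic on $\R^3$. So it is a constant plus a positive superposition of kernels $|z-\tilde z|^{-1}$. The average of such a kernel over $z_0$ is $O((L+|\tilde z|)^{-1})$. Hence $m(x,\xi)\lesssim|z|h(z)$ whenever $|z|\ge L$.

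Now let $|x|\lesssim L$, $\omega\in\theta$ and $y\in\Gamma_\theta$. We can write $\tau y=x-TV(\omega')$ with $\omega'\in\Sigma$, $|\omega'-\omega|\lesssim L^{-1/2}$ and $T\sim\tau|y|$. By \eqref{dilate}, $m(x,\omega)\lesssim m(x,\omega')\lesssim\tau|y||U_1(y)|$. Thus
\begin{equation}\label{mW}
m(x,\omega)\lesssim\tau W_\theta\qquad(|x|\lesssim L,\ \omega\in\theta).
\end{equation}

Let $\chi_1$ be a cutoff supported in $\{\rho\le2\}$ and equal to $1$ near $\Sigma$. Let $\varphi$ be a cutoff adapted to $B_{2CL}$ and equal to $1$ on $B_{CL}$, with $C$ large. Put $\psi=\chi_1(D)(\varphi Eg)$. For $x\in B_L$ and $|t|\le L$ we have $\psi_t=e^{-it/2}Eg+O(L^{-N}\|g\|_2)$. So Proposition \ref{green} and \eqref{dilate} give
\[
L\int|Eg|^2w^\tau\lesssim\cQ_L(m,\psi)+\|g\|_2^2 .
\]
By the symbol calculus and \eqref{schur} at scale $L$, we have $\cQ_L(m,\psi)\lesssim\cQ_L(m_1,Eg)$, where $m_1=m\jb{\operatorname{dist}(x,B_{2CL})/\sqrt L}^{-N}$. Next,
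\[
|\langle Eg,g^L_{x,\xi}\rangle|^2\sim L^{n/2}\big|E\big(ge^{-L|\cdot-\xi|^2/2}\big)(x)\big|^2,
\]
and $\int_B|Eg'|^2\lesssim L\|g'\|_2^2$ for every ball $B$ of radius $L$ and every $g'$. With \eqref{mW} and temperedness, these give $\cQ_L(m_1,Eg)\lesssim L\tau\sum W_\theta\int_\theta|g|^2$. Since $L\tau\ge1$, we obtain \eqref{farfield}.
\end{proof}

In the rest of this section, $X\subset\R^n$ is any $1$-separated set with at most $M$ points, where $M\ge2$. Its diameter is not restricted.

\begin{lemma}\label{sparse}
If all $\tau\ge1/M$, then $\|\cE_{p_c}g\|_{\ell^{p_c}(X)}\lesssim(\log M)^{1/p_c}\|g\|_{[M^{-20}]}$.
\end{lemma}

\begin{proof}
We may assume $M$ is large. Let $L=M^{40}$ and use caps of size $L^{-1/2}$. Divide $X$ into sets $X_Q$ by a grid of cubes $Q$ of side $L$. After splitting into $2^n$ classes, different $X_Q$ are at least $L$ apart.

Call a cap \emph{bad} if one of its normals makes an angle at most $L^{-1/4}$ with a line through two points of $X$. The bad caps have total measure $O(M^{-8})$. So they contribute $O(M^{-4}\|g\|_2)$ at each point.

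Fix a good cap $\theta$ and an index $\iota$. In $L^2(\theta)$ consider the unit vectors $e_x=|\theta|^{-1/2}e^{-i\tau x\cdot\omega}$ and the operators $S_Q=\sum_{x\in X_Q}\langle\cdot,e_x\rangle e_x$. Let $\Pi_Q$ be the spectral projection of $S_Q$ onto $[M^{-2},\infty)$. For $x,x'$ in different sets $X_Q$, one integration by parts gives
\[
|\langle e_x,e_{x'}\rangle|\lesssim(\tau L\cdot L^{-1/4}\cdot L^{-1/2})^{-1}\le M^{-9}.
\]
Therefore $\|\Pi_Q\Pi_{Q'}\|\le M^4\|S_QS_{Q'}\|\lesssim M^{-3}$ for $Q\ne Q'$. It follows that $\|\sum_Q\Pi_Q\|\lesssim1$.

Define $g_Q=\Pi_Qg$ on good caps, and $g_Q=0$ on bad caps. Then $\sum_Q\int_\theta|g_Q|^2\lesssim\int_\theta|g|^2$, so
\[
\sum_Q\|g_Q\|_{[M^{-20}]}^{p_c}\lesssim\|g\|_{[M^{-20}]}^{p_c}.
\]
For $x\in X_Q$ we have $|\langle(1-\Pi_Q)g_\iota,e_x\rangle|\le M^{-1}\|g_\iota\|_{L^2(\theta)}$. Summing over the caps gives $\cE_{p_c}(g-g_Q)(x)\lesssim M^{-1}\|g\|_2$, which is an acceptable error. To finish, bound $\|\cE_{p_c}g_Q\|_{\ell^{p_c}(X_Q)}$ by local constancy and Lemma \ref{local}.
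\end{proof}

\begin{lemma}\label{super}
If $p_c<p\le p_1$ and $M\ge2^{1/\al}$, then $\|\cE_pg\|_{\ell^p(X)}\lesssim\al^{-1/p}\|g\|_{[M^{-20}]}$, for arbitrary dilations $\tau\le1$.
\end{lemma}

\begin{proof}
Define $p_\pm$ by $n/p_\pm=n/p\mp c\al$, where $c=c(p_1)\le\frac12$ is so small that $p_+<\infty$. Let $\tilde p\in\{p_-,p,p_+\}$.

Suppose first that all $\tau\ge2^{-1/\al}$. Then $\cE_pg\sim\cE_{p_c}g$. Order $X$ by the size of this function. For $i\ge1$, apply Lemma \ref{sparse} to the first $\min\{2^{1+i/\al},M\}$ points. On the points not covered at step $i-1$, passing from $\ell^{p_c}$ to $\ell^{\tilde p}$ gains a factor $2^{-(i-1)/2n}$. Summing in $i$ and using $\al^{-1/p_c}\sim\al^{-1/p}$, we get
\[
\|\cE_pg\|_{\ell^{\tilde p}(X)}\lesssim\al^{-1/p}\|g\|_{[M^{-20}]}.
\]

In general, let $g^{(j)}$ be the part of the family with $\tau_{j+1}<\tau\le\tau_j$, where $\tau_j=2^{-j/\al}$. Put $h_j=\cE_pg^{(j)}$ and $a_j=\al^{-1/p}\|g^{(j)}\|_{[M^{-20}]}$. A cube of side $1/\tau_j$ contains $O(\tau_j^{-n})$ points of $X$. Keep from each such cube a point of $X$ where $h_j$ is largest, and rescale. The first case gives
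\[
\|h_j\|_{\ell^p(X)}\lesssim a_j,\qquad\|h_j\|_{\ell^{p_\pm}(X)}\lesssim2^{\mp cj}a_j .
\]
Fix an integer $N\ge p_1$ and expand $(\sum h_j)^p\le(\sum h_j^{p/N})^N$. Apply H\"older's inequality to each product, with $p_+$ for the largest index, $p_-$ for the smallest, and $p$ for the rest. This gains $2^{-cp(j_{\max}-j_{\min})/N}$. Hence $\|\sum h_j\|_{\ell^p(X)}^p\lesssim\sum a_j^p$. Finally, $\sum_j\|g^{(j)}\|_{[M^{-20}]}^{p_c}\le\|g\|_{[M^{-20}]}^{p_c}$.
\end{proof}

The upper bound in Corollary \ref{cor2} follows by taking finite subsets of translates of $\mathbb Z^n$. For the lower bound, take $g$ to be a bump and use stationary phase.

\section{Proof of Proposition \ref{block}}

The kernels that occur decay rapidly away from $\{|x|\sim2^k|t|\}$. So we may assume that all $f_k$ are supported in one cube $Q$ of side $\bar R=R^{1+2c_0}$, and we need only estimate $\mu$ on $3Q$. Put $J_*=J$ in case (a) and $J_*=1$ in case (b). Our goal is
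\begin{equation}\label{goal}
\|\mu\|_{p/2}\lesssim J_*^{1/r}J_\al^{2/p}\|F\|_p^2 .
\end{equation}

\subsection{The critical estimate and the small values}

We claim that
\begin{equation}\label{crit}
\|\mu\|_q\lesssim J_*^{1/n}J^{1/q}R^{-2\al(1-c_0)}\|F\|_{p_c}^2\lesssim J_*^{1/n}J^{1/q}R^{6c_0\al}\|F\|_p^2 .
\end{equation}
The second inequality is H\"older's. For the first, pair $\mu$ with $w\in L^n$, and apply Corollary \ref{weighted} with the same $U$ for all $k$. In case (a), use the first bound in Lemma \ref{pot}(b). In case (b), work on one cube of side $cR$ at a time, with $c$ small. Up to negligible errors, $\mu$ on this cube depends only on the data in $O(1)$ such cubes at distance $\sim R$. So the second bound in Lemma \ref{pot}(b) applies.

Let $\mu^*$ be the sequence of maxima of $\mu$ on the unit lattice cubes. By local constancy, $\|\mu^*\|_{\ell^q}\lesssim\|\mu\|_q$. Put $M=R^{4nc_0}$. If $M<2^{1/\al}$, then $\al J\lesssim1$, and \eqref{goal} follows from \eqref{crit} and $\ell^q\subset\ell^{p/2}$.

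Assume from now on that $M\ge2^{1/\al}$, so that $J_\al=1/\al$. Remove the $\lfloor M\rfloor$ largest terms of $\mu^*$. The $\ell^{p/2}$ norm of the rest is at most
\[
M^{-2\al/n}\|\mu^*\|_{\ell^q}\lesssim J_*^{1/n}J^{1/q}2^{-2c_0\al J}\|F\|_p^2\lesssim J_*^{1/r}\al^{-2/p}\|F\|_p^2 .
\]
It remains to prove, for each $1$-separated set $X\subset3Q$ with at most $M$ points, that
\begin{equation}\label{top}
\|\mu\|_{\ell^{p/2}(X)}\lesssim J_*^{1/r}\al^{-2/p}\|F\|_p^2 .
\end{equation}

\subsection{Wave packets}

Join two points of $X$ if their distance is less than $R^{9/10}$, and call the connected components $Z$ \emph{clusters}. Each has diameter at most $MR^{9/10}$. Fix a point $x_Z\in Z$.

Tile $Q$ by cubes $B$ of side $\sim R^{3/4}$, with centers $y_B$. Take a smooth partition of unity $\varphi_\vartheta$, homogeneous of degree zero, adapted to caps $\vartheta$ of size $R^{-1/4}$ with centers $\omega_\vartheta$. For $T=(k,B,\vartheta)$ put
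\[
f_T=\varphi_\vartheta(D)\chi(2^kD)(1_Bf_k).
\]
For fixed $k$, any subfamily of these packets is almost orthogonal in $L^2$, up to negligible errors. Also $\sum_\vartheta\|f_T\|_2^2\lesssim\int_B|f_k|^2$. In our range of times, $e^{-itP(2^kD)}f_T(x)$ is negligible unless $|x-y_B|\sim2^k|t|$ and $x$ lies within $R^{4/5}$ of the line $y_B+\R V(\omega_\vartheta)$. We say that $T$ \emph{meets} $Z$ if some point of $Z$ lies that close to this line.

Discard each cube $B$ that has a packet meeting two clusters. Such a cube lies within $C\bar RR^{-1/10}$ of a line through two points of $X$. So the discarded set $\Omega$ has measure $O(M^2\bar R^nR^{-1/10})$. Plancherel's theorem in $t$ gives $\int|u_k(x,t)|^2dt\lesssim\|f_k\|_2^2$. Hence the data on $\Omega$ contribute to $\mu(x)$ at most
\[
CR^{-(1-c_0)n/r}\int_\Omega F^2\lesssim\big(M^2R^{3nc_0-1/10}\big)^{1/r}\|F\|_p^2\le M^{-1}\|F\|_p^2 .
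\]
This is acceptable in \eqref{top}.

Each remaining packet meets at most one cluster. For $y\in B$, let $\varrho_Z(y)$ be $|B|^{-1}\sum\|f_T\|_2^2$, summed over the remaining packets from $B$ that meet $Z$. Then
\begin{equation}\label{share}
\sum_Z\int\varrho_Z^{p/2}\le\int\Big(\sum_Z\varrho_Z\Big)^{p/2}\lesssim\|F\|_p^p .
\end{equation}

\subsection{Estimating one cluster}

Let $2^j$ run over the dyadic sizes of $|t|$ in $\mu$. Let $h_{j,k}$ be the sum of the remaining packets of index $k$ that meet $Z$ and satisfy $|y_B-x_Z|\sim2^{j+k}$. For $x\in Z$, up to negligible errors,
\[
\mu(x)\lesssim\sum_{j,k}2^{-jn/r}\int_\R|e^{-itP(2^kD)}h_{j,k}(x)|^2dt .
\]
Use polar coordinates $\xi=\tau\omega$ and Plancherel's theorem in $t$. The right side is then comparable to $\cE_pg_Z(x)^2$, where $g_Z$ is the family
\[
g_{j,k,\tau}(\omega)=2^{-jn/2r}\,\tau^{n/2r+(n-1)/2}\,\widehat{h_{j,k}}(\tau\omega),\qquad\tau\sim2^{-k},\ \tau\le1,
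\]
with counting measure in $j,k$ and Lebesgue measure in $\tau$.

Let $\theta$ be a cap of size $M^{-20}$, which exceeds $R^{-1/20}$. Consider a packet of some $h_{j,k}$ whose spectrum meets the cone over $\theta$. Its cube $B$ lies in a set $\Gamma_{Z,\theta}$, which we take to be the double cone with vertex $x_Z$, direction $V(\theta)$ and aperture $CM^{-20}$, restricted to the distances $|y-x_Z|\sim2^{j+k}$ that occur. These sets overlap boundedly as $\theta$ varies, and
\[
\int_{\Gamma_{Z,\theta}}|y-x_Z|^{-n}dy\lesssim J_*|\theta| .
\]
By almost orthogonality and H\"older's inequality, again up to negligible errors,
\[
\frac1{|\theta|}\int_\theta|g_Z|^2\lesssim\frac1{|\theta|}\int_{\Gamma_{Z,\theta}}\frac{\varrho_Z(y)\,dy}{|y-x_Z|^{n/r}}
\lesssim J_*^{1/r}\Big(\frac1{|\theta|}\int_{\Gamma_{Z,\theta}}\varrho_Z^{p/2}\Big)^{2/p}.
\]
Since $p\ge p_c$, it follows that $\|g_Z\|_{[M^{-20}]}^p\lesssim J_*^{p/2r}\int\varrho_Z^{p/2}$. Lemma \ref{super} now gives
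\[
\sum_{x\in Z}\mu(x)^{p/2}\lesssim\al^{-1}J_*^{p/2r}\int\varrho_Z^{p/2}.
\]
Sum over $Z$ and use \eqref{share}. This proves \eqref{top}, and with it Proposition \ref{block}. \qed

\section{Appendix A: Proof of Lemma \ref{quad}}

Plurisubharmonicity is preserved by real linear maps acting in the same way on all $Y^a$, and by rotations of $(Y^2,Y^3)$. After such maps and a modulation, $V(\xi)=\xi$ and $z=(0,1,0)$.

Represent $e_1,e_2,e_3$ by $-i$ times the Pauli matrices. For $a,b\in\mathbb C^n$, let $c_j$ be the quaternion whose matrix has first column $(a_j,b_j)$. Put
\[
\cH U[a,b]=\sum\bar c_j(\cH U)_{jk}c_k\ge0 .
\]
With $\varpi=\zeta^1+i\zeta^2$, this differential operator has symbol $-(l_1\bar l_1+l_2\bar l_2)$, where
\[
l_1=\zeta^3\cdot a+\bar\varpi\cdot b,\qquad l_2=\varpi\cdot a-\zeta^3\cdot b .
\]
For a Schwartz function $\psi$, define
\begin{gather*}
F_\psi(Y)=\int e^{iY^1\cdot\xi-|Y^2-\xi|^2/2-|Y^3|^2/2}\,\widehat\psi(\xi)\,d\xi,\\
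a(Y)=\tfrac12(F_{D\psi}+Y^2F_\psi),\qquad b(Y)=-\tfrac i2Y^3F_\psi .
\end{gather*}
The lemma follows from the identity
\[
\langle A_z[U]\psi,\psi\rangle=c_n\int_\Y\cH U(Y)[a(Y),b(Y)]\,dY,\qquad c_n>0 .
\]
Both sides pair $U$ with a Schwartz function, so it is enough to check this for $U=e^{i\zeta\cdot Y}$.

On the right side, integration in $Y^1$ pairs $\widehat\psi(\xi-\zeta^1/2)$ with $\overline{\widehat\psi(\xi+\zeta^1/2)}$, as in the Weyl quantization. The Gaussian integral in $(Y^2,Y^3)$ produces the factor $e^{i\xi\cdot\zeta^2-|\zeta|^2/4}=K_z$. It also replaces $(Y^2,Y^3)$ by $(\xi+\frac i2\zeta^2+y,\ \frac i2\zeta^3+y')$, where $y,y'$ are independent centered Gaussian vectors with covariance $I/2$. Thus $a,\bar a,b,\bar b$ are replaced by
\[
\xi-\tfrac14\bar\varpi+\tfrac12y,\quad
\xi+\tfrac14\varpi+\tfrac12y,\quad
\tfrac14\zeta^3-\tfrac i2y',\quad
-\tfrac14\zeta^3+\tfrac i2y',
\]
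respectively. Taking expectations, $l_1\bar l_1$ and $l_2\bar l_2$ become
\[
(\xi\cdot\zeta^3)^2+\tfrac18|\zeta|^2\qquad\text{and}\qquad
(\xi\cdot\zeta^1)^2-\big(i\xi\cdot\zeta^2-\tfrac14|\zeta|^2\big)^2+\tfrac18|\zeta|^2 .
\]
Their sum is the negative of the multiplier \eqref{bracket}. This proves the identity. \qed

\section{Appendix B: The lower bounds}

\subsection{Plane waves}

Test on $e^{ix\cdot\xi_0}\varphi(x/\ell)$, where $\varphi$ is a bump and $\chi(\xi_0)\ne0$, and let $\ell\to\infty$. By \eqref{mellin}, \eqref{sqevol} and Fatou's lemma, $\|G^\la\|\gtrsim(\la-\frac12)^{-1/2}$ and $\|\Sq_R\|\gtrsim1$. This settles Theorem \ref{main} for $p\le p_c$. It also lets us assume below that $\e=\la-\la(p)$ is small and $R$ is large.

\subsection{Focusing}

Let $p\ge p_c$. Let $a$ be a bump supported near $\xi_0$ with $a(\xi_0)\neq0$, and put
\[
k_t(x)=\int e^{i(x\cdot\xi-t(\rho(\xi)-\rho(\xi_0)))}a(\xi)\,d\xi,\qquad\rho^*(x)=\max_{\omega\in\Sigma}x\cdot\omega .
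\]
Stationary phase gives
\[
|k_t(x)|\lesssim_N\jb x^{-\frac{n-1}2}\sum_\pm\jb{t\mp\rho^*(\pm x)}^{-N}.
\]
It also gives $|\int k_t(x)\,dt|\gtrsim|x|^{-\frac{n-1}2}$ for all $|x|\ge C$ in an open cone $\mathcal C$. For $f=\int\beta(t')k_{-t'}\,dt'$ we have $|e^{-it\rho(D)}f|=|\int\beta(t')k_{t-t'}\,dt'|$.

For $G^\la$, let $\Gamma=2^{1/\e}$ and $\beta(t)=\jb t^\al\beta_0(t/\Gamma)$, where $\beta_0$ is a bump equal to $1$ on $[-2,2]$. Then $|f(x)|\lesssim\jb x^{-n/p}\jb{x/\Gamma}^{-N}$, so $\|f\|_p^p\lesssim1/\e$.

Let $\Gamma^{1/2}\le t\le\Gamma$, and let $x\in\mathcal C$ with $C\le|x|\le\Gamma^{1/4}$. Replacing $\beta(t')$ by $\beta(t)$ causes a relative error $O(\Gamma^{-1/4})$. So $|e^{-it\rho(D)}f(x)|\gtrsim t^\al|x|^{-\frac{n-1}2}$. By \eqref{mellin}, $G^\la f(x)\gtrsim\e^{-1/2}|x|^{-\frac{n-1}2}$ for these $x$. Hence
\[
\|G^\la f\|_p^p\gtrsim\e^{-p/2}\int_{C\le|x|\le\Gamma^{1/4}}|x|^{-n-p\al}dx\gtrsim\e^{-p/2}(\al+\e)^{-1}.
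\]
This is the lower bound in \eqref{maineq}.

For $\Sq_R$, take $\beta(t)=\beta_1(t/R)$, where $\beta_1$ is supported in $[\frac12,3]$ and equals $1$ on $[1,2]$. Then $\|f\|_p\lesssim R^{-\al}$. Since $\widehat\eta$ is analytic, it vanishes on no interval. So \eqref{sqevol} gives $\Sq_Rf(x)\gtrsim|x|^{-\frac{n-1}2}$ for $x\in\mathcal C$ with $C\le|x|\le R^{1/4}$. This yields the lower bound $R^\al J_\al^{1/p}$.

\subsection{Besicovitch sets}

Let $2\le p\le p_c$. We run Fefferman's argument \cite{F} on products of Keich's sets \cite{K}; compare \cite{FS}. For $\epsilon\in\{0,1\}^m$ put
\[
l_\epsilon(t)=\sum_{i=1}^m\epsilon_i2^{-i}(t-i/m).
\]
For $2\le t\le3$ these numbers are $2^{-m}$-separated. For $0\le t\le\frac12$, the terms with $i>mt$ add up to $O(2^{-mt}/m)$. So the $2^{-m}$-neighborhood of the numbers $l_\epsilon(t)$ then has measure $O(1/m)$.

Choose $m$ with $2^{-m}\sim C_1R^{-1/2}$, where $C_1$ is large. Take all lines
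\[
t\mapsto R\big(l_{\epsilon^1}(t),\dots,l_{\epsilon^{n-1}}(t),t\big).
\]
The parts $2\le t\le3$ are the axes of disjoint tubes $T$ of radius $\sim C_1R^{1/2}$ and total measure $\sim R^n$. The parts $0\le t\le\frac12$ are the axes of tubes $T^*$ of half that radius. Their union $\mathcal K$ has measure $O(R^nm^{1-n})$.

Let $f_T=e^{ix\cdot\xi_T}\varphi_T$, where $\varphi_T$ is a bump on $T$ equal to $1$ on its concentric half. Choose $\xi_T$ with $\rho(\xi_T)=\rho(\xi_0)$ and with $\nabla\rho(\xi_T)$ parallel to $T$. For $|t|\lesssim R$,
\[
|e^{it\rho(D)}\chi(D)f_T(x)|=|\chi(\xi_0)|\,\varphi_T\big(x+t\nabla\rho(\xi_T)\big)+O(C_1^{-2}).
\]
Hence $\Sq_Rf_T\gtrsim1$ on $T^*$. For $f=\sum\pm f_T$ with random signs, $\|f\|_p^p\lesssim R^n$ and
\[
R^n\lesssim\mathbb E\int_{\mathcal K}|\Sq_Rf|^2\lesssim|\mathcal K|^{1/r}\,\|\Sq_R\|_{L^p\to L^p}^2\,R^{2n/p}.
\]
Thus $\|\Sq_R\|_{L^p\to L^p}\gtrsim m^{(n-1)/2r}\sim(\log R)^{(n-1)(\frac12-\frac1p)}$. This completes the proofs of Theorems \ref{main} and \ref{general}. \qed

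\begin{thebibliography}{GOW}

\bibitem[A1]{A1} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003).

\bibitem[A2]{A2} S. Alesker, \emph{Quaternionic Monge--Amp\`ere equations}, J. Geom. Anal. 13 (2003).

\bibitem[B]{B} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993).

\bibitem[C]{C} A. Carbery, \emph{The boundedness of the maximal Bochner--Riesz operator on $L^4(\R^2)$}, Duke Math. J. 50 (1983).

\bibitem[CGT]{CGT} A. Carbery, G. Gasper and W. Trebels, \emph{Radial Fourier multipliers of $L^p(\R^2)$}, Proc. Nat. Acad. Sci. U.S.A. 81 (1984).

\bibitem[Ch]{Ch} M. Christ, \emph{On almost everywhere convergence of Bochner--Riesz means in higher dimensions}, Proc. Amer. Math. Soc. 95 (1985).

\bibitem[F]{F} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971).

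\bibitem[FS]{FS} R. J. Fern\'andez-Delgado and M. de la Salle, \emph{A construction of Kakeya sets in arbitrary dimension}, arXiv:2607.14824.

\bibitem[GJW]{GJW} S. Gan, Y. Jing and S. Wu, \emph{New bounds for Stein's square function in $\R^3$}, arXiv:2104.14731.

\bibitem[GOW]{GOW} S. Gan, C. Oh and S. Wu, \emph{New bounds for Stein's square functions in higher dimensions}, arXiv:2108.11567.

\bibitem[HNS]{HNS} Y. Heo, F. Nazarov and A. Seeger, \emph{Radial Fourier multipliers in high dimensions}, Acta Math. 206 (2011).

\bibitem[KS]{KS} M. Kaneko and G. Sunouchi, \emph{On the Littlewood--Paley and Marcinkiewicz functions in higher dimensions}, T\^ohoku Math. J. 37 (1985).

\bibitem[K]{K} U. Keich, \emph{On $L^p$ bounds for Kakeya's maximal function and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. 31 (1999).

\bibitem[L]{L} S. Lee, \emph{Square function estimates for the Bochner--Riesz means}, Anal. PDE 11 (2018).

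\bibitem[LRS]{LRS} S. Lee, K. M. Rogers and A. Seeger, \emph{Improved bounds for Stein's square functions}, Proc. London Math. Soc. 104 (2012).

\bibitem[LS]{LS} S. Lee and A. Seeger, \emph{On radial Fourier multipliers and almost everywhere convergence}, J. London Math. Soc. 91 (2015).

\bibitem[OAI]{OAI} OpenAI, manuscript on Euclidean local smoothing in all dimensions, October 25, 2026.

\bibitem[PS]{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. 129 (2007).

\bibitem[Se1]{Se1} A. Seeger, \emph{On quasiradial Fourier multipliers and their maximal functions}, J. Reine Angew. Math. 370 (1986).

\bibitem[Se2]{Se2} A. Seeger, \emph{Some inequalities for singular convolution operators in $L^p$-spaces}, Trans. Amer. Math. Soc. 308 (1988).

\bibitem[Ser]{Ser} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).

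\bibitem[St]{St} E. M. Stein, \emph{Localization and summability of multiple Fourier series}, Acta Math. 100 (1958).

\bibitem[Tao]{Tao} T. Tao, \emph{The Bochner--Riesz conjecture implies the restriction conjecture}, Duke Math. J. 96 (1999).

\bibitem[Te]{Te} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.

\bibitem[W]{W} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: a harmonic analytic perspective}, arXiv:2611.30274.

\bibitem[Z]{Z} M. Zworski, \emph{Semiclassical Analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
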